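\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Law}{\operatorname{Law}}

\begin{document}

\title{Bass martingales on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brenier's theorem has a martingale counterpart: among all martingales in $\R^d$ with given irreducible marginals, the one closest to Brownian motion is a Bass martingale. This result rests on the Legendre transform and on Gaussian convolution, and therefore on the linear structure of the state space.

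We prove the martingale counterpart of McCann's theorem. On a closed Riemannian manifold, any two probability measures are joined by a unique martingale closest to Brownian motion. Before the terminal time it is a smooth elliptic diffusion, with bounds of sharp order which do not depend on the marginals, and it is quantitatively stable. No irreducibility, curvature or Ma--Trudinger--Wang condition is needed. We then show that the Bass functional detects sectional curvature. The Euclidean variational formula for the optimal cost splits into two inequalities, which characterize nonnegative and nonpositive sectional curvature, and the formula itself holds exactly on flat manifolds.

\bigskip
\noindent\emph{Keywords:} Martingale transport, Bass martingale, McCann's theorem, manifold-valued martingale, sectional curvature.

\smallskip
\noindent\emph{Mathematics Subject Classification (2020):} Primary 60G44, 49Q22; Secondary 58J65, 35K55.
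\end{abstract}

\maketitle

\section{Introduction}

\subsection{Martingale optimization on a manifold}

Let $(N,g)$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\geqslant1$, with distance $\dist$ and diameter $D$. Let $\PP(N)$ be the set of its probability measures and fix a horizon $T>0$. We identify symmetric $2$-tensors with self-adjoint endomorphisms, and write $I$ for the identity and $|\cdot|$ for the Hilbert--Schmidt norm.

Let $X=(X_t)_{0\leqslant t\leqslant T}$ be a continuous adapted process in $N$. Let $\theta_t$ be a positive semidefinite self-adjoint endomorphism of $T_{X_t}N$, progressively measurable, with $\E\int_0^T|\theta_t|^2\,dt<\infty$. We call $X$ a \emph{martingale with volatility $\theta$} if
\begin{equation}\label{eq:mart}
h(X_t)-\tfrac12\int_0^t\tr\big(\theta_s^2\,\nabla^2h(X_s)\big)\,ds
\end{equation}
is a real martingale for every $h\in C^\infty(N)$. These are the usual manifold-valued martingales \cite{Em89} whose quadratic variation is integrable and absolutely continuous. Brownian motion is the case $\theta=I$. For $\mu,\nu\in\PP(N)$ the \emph{martingale Benamou--Brenier problem} is
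\begin{equation}\label{MBB}\tag{MBB}
MT_T(\mu,\nu)\coloneqq\inf_{X_0\sim\mu,\ X_T\sim\nu}\E\Big[\int_0^T|\theta_t-I|^2\,dt\Big].
\end{equation}
With $\R^d$ in place of $N$, this is the problem of Backhoff-Veraguas, Beiglb\"ock, Huesmann and K\"allblad \cite{BBHK20}, whose solution is known as stretched Brownian motion. Restricting to symmetric volatilities loses nothing, because $|A-I|\geqslant|(AA^\top)^{1/2}-I|$ for every square matrix $A$.

\subsection{Bass martingales without a linear structure}

In $\R^d$, a Bass martingale has the form $\nabla v_t(B_t)$. Here $B$ is a Brownian motion, whose initial law is called the Bass measure, and $v_t=v\ast\gamma^{T-t}$ is the convolution of a convex function $v$ with the centered Gaussian law of covariance $(T-t)I$. For irreducible marginals with second moments, stretched Brownian motion is of this form \cite{BBST23}.

The formula has no meaning on $N$, where all convex functions are constant. What does carry over is the equation solved by
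\begin{equation}\label{eq:flat}
\varphi_t(x)=v_t^\ast(x)-\tfrac12|x|^2+\tfrac d2(T-t),
\end{equation}
where $v_t^\ast$ is the Legendre transform of $v_t$.

\begin{definition}\label{def:bass}
A \emph{potential} is a continuous function $\varphi$ on $[0,T]\times N$ which is smooth on $[0,T)\times N$ and satisfies there $I+\nabla^2\varphi_t>0$ and
\begin{equation}\label{eq:HJB}
\partial_t\varphi=\tfrac12(\tr\sigma-d),\qquad \sigma_t\coloneqq(I+\nabla^2\varphi_t)^{-1}.
\end{equation}
A \emph{Bass martingale} with potential $\varphi$ is a martingale $X$ with volatility $\sigma_t(X_t)$. Its \emph{Bass measure} $\hat\alpha$ is the law of $\exp_{X_0}\nabla\varphi_0(X_0)$.
\end{definition}

For \eqref{eq:flat} we recover the Euclidean notions. In $\R^d$ the Legendre transform turns \eqref{eq:HJB} into the heat equation. On a curved space we have to work with the fully nonlinear equation, which is not uniformly parabolic.

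\subsection{Main results}

Our first result is the analogue for martingales of McCann's extension \cite{Mc01} of Brenier's theorem \cite{Br91}.

\begin{theorem}\label{thm:main}
Let $\mu,\nu\in\PP(N)$ be arbitrary. There is a Bass martingale $\hat X$ with $\hat X_0\sim\mu$ and $\hat X_T\sim\nu$, and its potential $\hat\varphi$ is unique up to an additive constant. The martingale $\hat X$ is the unique in law optimizer of \eqref{MBB}. Moreover,
\begin{equation}\label{eq:duality}
MT_T(\mu,\nu)=\max_{\varphi\textnormal{ potential}}2\Big(\int\varphi_0\,d\mu-\int\varphi_T\,d\nu\Big)\leqslant D^2,
\end{equation}
and up to constants $\hat\varphi$ is the only maximizer.
\end{theorem}

Thus a martingale is optimal between its marginals if and only if it is a Bass martingale. Convex order and irreducibility play no role. For example, any two Dirac masses are joined by a canonical elliptic martingale diffusion. The second result makes the regularity of $\hat X$ quantitative.

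\begin{theorem}\label{thm:reg}
There is a constant $C=C(N,g,T)$ such that every potential satisfies
\begin{equation}\label{eq:bounds}
e^{-C/(T-t)}I\leqslant\sigma_t\leqslant\Lambda(t)I,\qquad\Lambda(t)\coloneqq d+2D\sqrt{\frac{d}{T-t}} .
\end{equation}
For $\varepsilon>0$, each derivative of $\sigma$ is bounded on $[0,T-\varepsilon]\times N$ independently of the potential. If $(\hat X,\sigma)$ belongs to $(\mu,\nu)$, if $\sigma'$ belongs to $(\mu',\nu')$, and if $\delta\coloneqq\W_1(\mu,\mu')+\W_1(\nu,\nu')$, then
\begin{gather}
|MT_T(\mu,\nu)-MT_T(\mu',\nu')|\leqslant2D\delta,\label{eq:stab1}\\
\Big(\E\int_0^T|\sigma_t-\sigma'_t|(\hat X_t)\,dt\Big)^2\leqslant4D\big(dT+4D\sqrt{dT}\,\big)\,\delta.\label{eq:stab2}
\end{gather}
\end{theorem}

Here $\W_p$ is the Wasserstein distance. Both bounds in \eqref{eq:bounds} are of sharp order as $t\uparrow T$, already on the circle. Classical transport behaves differently. Its regularity requires the Ma--Trudinger--Wang condition \cite{MTW05}, and one negative sectional curvature suffices to produce smooth positive densities with a discontinuous optimal map \cite{Lo09}.

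\smallskip

Curvature does appear when martingale transport is compared with classical transport. Let $P_t=e^{t\Delta/2}$ be the heat semigroup and put
\[
\B_T(\alpha)\coloneqq\W_2^2(\alpha P_T,\nu)-\W_2^2(\alpha,\mu),\qquad\alpha\in\PP(N).
\]
In $\R^d$ we have $\B_1=\textnormal{const}-2\mathcal V$, where $\mathcal V$ is the \emph{Bass functional} of Backhoff-Veraguas, Schachermayer and Tschiderer \cite{BST23}. For marginals in convex order, their main theorem says that $MT_1(\mu,\nu)=\sup\B_1$ and that the maximizers are the Bass measures, all measures having finite second moments. Our third result determines what remains of this on $N$.

\begin{theorem}\label{thm:curv}
Write $\hat\alpha$ for the Bass measure of the Bass martingale from $\mu$ to $\nu$ with horizon $T$. In the following, the relations are required for all $\mu,\nu\in\PP(N)$ and all $T>0$.
\begin{enumerate}[label=(\arabic*)]
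\item $N$ has nonnegative sectional curvature if and only if $\sup\B_T\leqslant MT_T(\mu,\nu)$.
\item $N$ has nonpositive sectional curvature if and only if $\B_T(\hat\alpha)\geqslant MT_T(\mu,\nu)$.
\item $N$ is flat if and only if $\sup\B_T=MT_T(\mu,\nu)$.
\end{enumerate}
\end{theorem}

For $\nu=\mu P_T$ the cost vanishes, and the inequality in (1) says that the heat flow contracts $\W_2$. By von Renesse and Sturm \cite{vRS05}, this characterizes nonnegative Ricci curvature. Admitting all martingales instead of Brownian motion alone therefore replaces Ricci curvature by sectional curvature.

\smallskip

The central step is the lower bound in \eqref{eq:bounds}, which we prove in Section \ref{sec:est}. Theorems \ref{thm:main} and \ref{thm:reg} are proved in Section \ref{sec:exist}, and Theorem \ref{thm:curv} in Section \ref{sec:curv}. We do not treat noncompact manifolds, nor smoothness at $t=T$ for smooth $\nu$.

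\subsection{Related literature}

The construction $\nabla v_t(B_t)$ originates in Bass' solution of the Skorokhod embedding problem \cite{Ba83}. Dynamic martingale transport in $\R^d$, with its dual Hamilton--Jacobi--Bellman equations and verification arguments, was developed in \cite{TT13,Lo18,HT19,BBHK20}. The results closest to ours are the structure theorem of \cite{BBST23}, its extension to reducible pairs \cite{ST24}, and the variational theory of \cite{BST23,BPS24}. Beiglb\"ock, Hasenbichler and Pammer \cite{BHP26} recently showed that in $\R^d$, $d\geqslant2$, a Bass martingale need not be optimal and the optimizer need not be stable, even for irreducible, compactly supported marginals; see also \cite{BJ22}. Theorems \ref{thm:main} and \ref{thm:reg} exclude both phenomena on closed manifolds.

\smallskip

Martingales on manifolds with a prescribed terminal random variable are a classical subject, see e.g.\ \cite{Ke90}. Their relation to the convex order goes back to \'Emery and Mokobodzki \cite{EM91}, and Gozlan, Malamut and Ohta \cite{GMO26} study projections in convex order on $\mathrm{CAT}(\kappa)$ spaces. Diffusive transport on flat tori, with a different cost, is considered in \cite{BBV26}. We know of no earlier treatment of \eqref{MBB} on a curved space. A different transport characterization of sectional curvature bounds, by entropies of lower-dimensional measures, is due to Ketterer and Mondino \cite{KM18}.

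\smallskip

After time reversal, \eqref{eq:HJB} is a real analogue of Donaldson's $J$-flow \cite{Do99}, and its nonlinearity is a Hessian quotient. Second order estimates for the corresponding elliptic equation were proved by Lu \cite{Lu24} in Euclidean domains and by Sroka \cite{Sr25} on Riemannian surfaces. Our lower bound uses Hamilton's maximum principle for tensors \cite{Ha82} with Andrews' refinement \cite{An07}, in which the first derivatives of the test vector field are chosen freely. We combine it with a barrier on the unit tangent bundle.

\section{Preliminaries}

\noindent We collect some elementary properties of potentials and state the classical results that will be used.

\subsection{Semiconvex functions}

Let $\K^\circ\coloneqq\{f\in C^\infty(N):I+\nabla^2f>0\}$ and let $\K$ be its closure in $C(N)$. Both sets are convex. A potential satisfies $\varphi_t\in\K$ for all $t\in[0,T]$.

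\begin{lemma}\label{lem:K}
Every $f\in\K$ is $D$-Lipschitz and satisfies $\max f-\min f\leqslant D^2/2$. In particular, $\K$ is compact modulo constants.
\end{lemma}

\begin{proof}
We may assume $f\in\K^\circ$. Then $f(\exp_xu)\geqslant f(x)+\langle\nabla f(x),u\rangle-|u|^2/2$ for all $u\in T_xN$. Taking for $x$ a maximum point bounds the oscillation. Taking any $x$ and $u=\nabla f(x)$ then gives $|\nabla f(x)|^2\leqslant D^2$.
\end{proof}

\begin{lemma}\label{lem:comp}
Any two potentials satisfy $\varphi-\psi\leqslant\max(\varphi_T-\psi_T)$. In particular, $\min\varphi_T\leqslant\varphi\leqslant\max\varphi_T$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$ and suppose that $\varphi-\psi+\varepsilon t$ attains its maximum at a time $t<T$. At that point $\partial_t(\varphi-\psi)\leqslant-\varepsilon$. Also $\nabla^2\varphi\leqslant\nabla^2\psi$, so that $\partial_t\varphi\geqslant\partial_t\psi$ by \eqref{eq:HJB}, a contradiction. Now let $\varepsilon\downarrow0$. The last assertion follows because constants are potentials.
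\end{proof}

Given a potential, we write
\[
m\coloneqq\tr\sigma,\qquad L\coloneqq\partial_t+\tfrac12\sum_{i,j}(\sigma^2)_{ij}\nabla_i\nabla_j ,
\]
in an orthonormal frame. The operator $L$ acts on functions and on tensor fields. Differentiating \eqref{eq:HJB} in time, and using $\tr(\sigma^2\nabla^2\varphi)=m-|\sigma|^2$, we find
\begin{equation}\label{eq:L}
Lm=0,\qquad L\varphi=-\tfrac12|\sigma-I|^2.
\end{equation}

\subsection{The dual functional}

Put $\D(\varphi;\mu,\nu)\coloneqq2\big(\int\varphi_0\,d\mu-\int\varphi_T\,d\nu\big)$.

\begin{lemma}\label{lem:ver}
Let $\varphi$ be a potential and let $X$ be a martingale from $\mu$ to $\nu$ with volatility $\theta$. Then, with $\sigma_t$ evaluated at $X_t$,
\[
\E\int_0^T|\theta_t-I|^2\,dt=\D(\varphi;\mu,\nu)+\E\int_0^T\big|\sigma_t^{-1/2}(\theta_t-\sigma_t)\big|^2\,dt .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:HJB},
\[
2\partial_t\varphi+\tr(\theta^2\nabla^2\varphi)+|\theta-I|^2=\tr\sigma+\tr(\theta\sigma^{-1}\theta)-2\tr\theta=\big|\sigma^{-1/2}(\theta-\sigma)\big|^2.
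\]
Apply It\^o's formula to $\varphi_t(X_t)$ on $[0,T-\varepsilon]$, take expectations, and let $\varepsilon\downarrow0$ using monotone convergence and the continuity of $\varphi$.
\end{proof}

\subsection{Classical results}

\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item\label{A} For $f\in\K^\circ$, equation \eqref{eq:HJB} has a smooth solution on some interval $[T-\varepsilon,T]$ with $\varphi_T=f$. If a smooth solution on $[t_1,t_2]\times N$ satisfies $\kappa^{-1}I\leqslant\sigma\leqslant\kappa I$, then its derivatives of order $k\geqslant1$ are bounded on $[t_1,t_2-\varepsilon]\times N$ in terms of $N,g,\kappa,\varepsilon,k$. These are short-time existence and the Evans--Krylov and Schauder estimates \cite{Kr87,Li96}. They apply after time reversal, since $A\mapsto-\tr(I+A)^{-1}$ is smooth, concave and uniformly elliptic on the convex set $\{\kappa^{-1}I\leqslant I+A\leqslant\kappa I\}$.
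\item\label{Bf} If $\sigma$ is smooth and positive definite on $[0,t_2]\times N$, the martingale problem for $\frac12\tr(\sigma_t^2\nabla^2)$ is well posed for every initial law. For $t>0$ the law of $X_t$ has a smooth positive density, and it depends weakly continuously on $\sigma\in C^\infty$; see \cite{SV79,Li96}.
\item\label{Cf} Let $f\in C(N)$ be such that $s\mapsto f(\omega(s))+s^2/2$ is convex for every unit speed geodesic $\omega$. By Greene and Wu \cite[Section 2]{GW79}, for each $\varepsilon>0$ there is a smooth $f_\varepsilon$ with $|f-f_\varepsilon|<\varepsilon$ and $\nabla^2f_\varepsilon>-(1+\varepsilon)I$. Dividing by $1+\varepsilon$, we see that $f\in\K$.
\end{enumerate}

\section{Universal bounds for the volatility}\label{sec:est}

\noindent In the next three lemmas, $\varphi$ is a solution of \eqref{eq:HJB} which is smooth on a closed slab $[t_1,T]\times N$, where $0\leqslant t_1<T$, and $\varphi_t\in\K^\circ$ for all $t\in[t_1,T]$. We write $\tau\coloneqq T-t$. Constants $C$ depend only on $(N,g,T)$ and may change from line to line. By Lemmas \ref{lem:K} and \ref{lem:comp}, $|\nabla\varphi|\leqslant D$ and the oscillation of $\varphi$ on the slab is at most $D^2/2$.

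\begin{lemma}\label{lem:upper}
We have $m_t\leqslant\Lambda(t)$ for $t_1\leqslant t<T$.
\end{lemma}

\begin{proof}
By shrinking the slab, it suffices to treat $t=t_1$. Let $\tau_1\coloneqq T-t_1$ and $A>0$, and consider a maximum point of $F\coloneqq\tau(m-d)-A\varphi$. If it occurs before time $T$, then by \eqref{eq:L}
\[
0\geqslant LF=-(m-d)+\tfrac A2|\sigma-I|^2\geqslant-(m-d)+\tfrac{A}{2d}(m-d)^2,
\]
so that $m-d\leqslant2d/A$ there. In either case $\tau(m-d)\leqslant2d\tau_1/A$ at the maximum point. Hence
\[
\tau_1(m_{t_1}-d)\leqslant2d\tau_1/A+AD^2/2
\]
on $N$. Choose $A=2\sqrt{d\tau_1}/D$.
\end{proof}

From now on $\Lambda=\Lambda(t)$. Note that $\sigma\leqslant\Lambda I$, $\Lambda\geqslant1$ and $\Lambda^2\leqslant C/\tau$.

\smallskip

In $\R^d$ one has $L\sigma=0$, which expresses that $\nabla^2v_t(B_t)$ is a martingale. On $N$, the tensor $L\sigma$ contains products of the curvature with third derivatives of $\varphi$, for which we have no bound. The next lemma shows that these terms cancel exactly if the test vector is moved in a suitable way.

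\begin{lemma}\label{lem:key}
We have $|L\nabla\varphi|\leqslant C\Lambda^2$. Moreover, let $t<T$, let $\xi_0\in T_xN$ be a unit vector, and suppose that $\eta\coloneqq\sigma_t(x)\xi_0$ satisfies $|\eta|\leqslant1$. Then $\xi_0$ extends to a smooth time-dependent vector field $\xi$ near $(t,x)$ such that, at $(t,x)$,
\[
L\langle\sigma\xi,\xi\rangle=0,\qquad|\nabla\xi|\leqslant C|\eta|,\qquad|L\xi|\leqslant C\Lambda^2 .
\]
\end{lemma}

\begin{proof}
We use an orthonormal frame in which $\sigma_t(x)$ is diagonal, with eigenvalues $\lambda_i$. Indices on $\varphi$ denote covariant derivatives, taken from left to right. Sums over $i$ are written out, and other repeated indices are summed. With the convention $\varphi_{ijk}-\varphi_{ikj}=R_{pijk}\varphi_p$, the Ricci identities give
\begin{equation}\label{eq:ricci3}
\varphi_{ijk}=\varphi_{jki}+R_{pjik}\varphi_p
\end{equation}
and $\varphi_{ijkl}=\varphi_{klji}+S_{ijkl}$, where
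\begin{align*}
S_{ijkl}={}&R_{pjil}\varphi_{pk}+R_{pjik}\varphi_{pl}+R_{pkil}\varphi_{pj}+R_{pkjl}\varphi_{pi}\\
&+(\nabla_lR_{pjik}+\nabla_iR_{pkjl})\varphi_p .
\end{align*}
Differentiating \eqref{eq:HJB} once gives $2\partial_t\varphi_k=-\sum_i\lambda_i^2\varphi_{iik}$. By \eqref{eq:ricci3},
\[
2(L\nabla\varphi)_k=-\sum_i\lambda_i^2R_{piik}\varphi_p ,
\]
which proves the first assertion.

Put $W\coloneqq I+\nabla^2\varphi=\sigma^{-1}$. At $(t,x)$ define vectors $u_i,\rho_i$ and a number $Z$ by
\[
u_i\coloneqq(\nabla_iW)\eta,\qquad(\rho_i)_j\coloneqq R_{pjik}\varphi_p\eta_k,\qquad Z\coloneqq\sum_i\lambda_i^2S_{iikl}\eta_k\eta_l .
\]
Clearly $|\rho_i|\leqslant C|\eta|$. To bound $Z$, we use $\nabla^2\varphi\,\eta=\xi_0-\eta$ in the first two terms of $S$, and $\lambda_i^2\varphi_{pi}=(\lambda_i-\lambda_i^2)\delta_{pi}$ in the next two. As $|\eta|\leqslant1$, this yields
\begin{equation}\label{eq:Z}
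|Z|\leqslant C\Lambda^2|\eta| .
\end{equation}

By \eqref{eq:ricci3}, the $i$-th column of the symmetric matrix $V\coloneqq\nabla_\eta W$ is $u_i+\rho_i$. Differentiating \eqref{eq:HJB} twice gives
\[
\langle(\partial_tW)\eta,\eta\rangle=-\tfrac12\sum_i\lambda_i^2\varphi_{iikl}\eta_k\eta_l+\tr(\sigma^2V\sigma V),
\]
and therefore
\[
\langle(LW)\eta,\eta\rangle=\sum_i\lambda_i^2\,|\sigma^{1/2}(u_i+\rho_i)|^2-\tfrac12Z .
\]
From $\sigma=W^{-1}$ we obtain $(\nabla_i\sigma)\xi_0=-\sigma u_i$ and
\[
\langle(L\sigma)\xi_0,\xi_0\rangle=-\langle(LW)\eta,\eta\rangle+\sum_i\lambda_i^2\,|\sigma^{1/2}u_i|^2 .
\]
For any extension $\xi$ of $\xi_0$, the product rule now gives, at $(t,x)$,
\begin{align*}
L\langle\sigma\xi,\xi\rangle
&=\langle(L\sigma)\xi_0,\xi_0\rangle+\sum_i\lambda_i^2\big(-2\langle\sigma u_i,\nabla_i\xi\rangle+|\sigma^{1/2}\nabla_i\xi|^2\big)+2\langle\eta,L\xi\rangle\\
&=\sum_i\lambda_i^2\big(|\sigma^{1/2}(u_i-\nabla_i\xi)|^2-|\sigma^{1/2}(u_i+\rho_i)|^2\big)+\tfrac12Z+2\langle\eta,L\xi\rangle .
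\end{align*}
The values of $\nabla\xi$ and $\partial_t\xi$ at one point can be prescribed freely, and hence so can those of $\nabla\xi$ and $L\xi$. We choose
\[
\nabla_i\xi=-\rho_i,\qquad L\xi=-\frac{Z}{4|\eta|^2}\,\eta .
\]
Then $L\langle\sigma\xi,\xi\rangle=0$, and $|L\xi|\leqslant C\Lambda^2$ by \eqref{eq:Z}.
\end{proof}

The barrier in the next proof has a probabilistic motivation. If the volatility stayed very small in a direction $\xi$, then along the Bass martingale $\langle\nabla\varphi,\xi\rangle$ would move almost like a standard Brownian motion. But it cannot leave $[-D,D]$.

\begin{lemma}\label{lem:lower}
We have $\sigma_t\geqslant e^{-C/(T-t)}I$ for $t_1\leqslant t<T$.
\end{lemma}

\begin{proof}
Let $A\geqslant T$ be a constant to be chosen. For $t_1\leqslant t<T$ and unit vectors $e\in T_xN$ put
\[
F(t,x,e)\coloneqq\log\langle\sigma_t(x)e,e\rangle+\frac{A}{\tau}\big(2D+\langle\nabla\varphi_t(x),e\rangle\big).
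\]
The last bracket lies in $[D,3D]$. Thus $F\to+\infty$ uniformly as $t\uparrow T$, and $F$ attains its minimum at some $(t_0,x_0,\xi_0)$ with $t_0<T$. Until the last paragraph of the proof, everything is evaluated at $(t_0,x_0)$. Set $\eta\coloneqq\sigma\xi_0$.

Suppose first that $|\eta|\leqslant1$. Let $\xi$ be the field of Lemma \ref{lem:key}, and set
\[
e\coloneqq\xi/|\xi|,\qquad q\coloneqq\langle\sigma\xi,\xi\rangle,\qquad n\coloneqq\log|\xi|^2,\qquad y\coloneqq\langle\nabla\varphi,e\rangle .
\]
By the chain rule, $|\nabla e|+|\nabla n|\leqslant C|\eta|$ and $|Le|+|Ln|\leqslant C\Lambda^2$. Since $\sigma\nabla^2\varphi\,\xi_0=\xi_0-\eta$, there is a constant $C_1\geqslant1$, independent of $A$, with
\begin{equation}\label{eq:grad}
|\sigma\nabla y-\xi_0|\leqslant C_1\Lambda|\eta|,\qquad|\sigma\nabla n|\leqslant C_1\Lambda|\eta| .
\end{equation}
Moreover $\lambda_i^2|\nabla_i\nabla\varphi|=|\lambda_i-\lambda_i^2|\leqslant\Lambda^2$, so that
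\[
|Ly|=\Big|\langle L\nabla\varphi,e\rangle+\sum_i\lambda_i^2\langle\nabla_i\nabla\varphi,\nabla_ie\rangle+\langle\nabla\varphi,Le\rangle\Big|\leqslant C\Lambda^2 .
\]

Assume now that even $C_1\Lambda|\eta|\leqslant1/4$. The function
\[
H(t,x)\coloneqq F(t,x,e(t,x))=\log q-n+\frac A\tau(2D+y)
\]
has a local minimum at $(t_0,x_0)$ relative to $\{t\geqslant t_0\}$. Hence $\nabla H=0$ and $LH\geqslant0$. The first relation, \eqref{eq:grad} and $A/\tau\geqslant1$ give
\[
|\sigma\nabla\log q|=\Big|\sigma\nabla n-\frac A\tau\sigma\nabla y\Big|\geqslant\frac{3A}{4\tau}-\frac14\geqslant\frac{A}{2\tau}.
\]
Because $Lq=0$, we have $L\log q=-\frac12|\sigma\nabla\log q|^2$. Using $\Lambda^2\leqslant C/\tau$, we arrive at
\[
0\leqslant LH\leqslant-\frac{A^2}{8\tau^2}+C\Lambda^2+\frac{3DA}{\tau^2}+\frac{CA\Lambda^2}{\tau}\leqslant\frac{A}{\tau^2}\Big(C_2-\frac A8\Big),
\]
with $C_2$ independent of $A$. For $A\coloneqq\max\{T,8C_2+1\}$ this is impossible.

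With this choice of $A$ we therefore have $|\eta|>1/(4C_1\Lambda)$, an inequality which is trivial in the remaining case $|\eta|>1$. Consequently
\[
\langle\sigma\xi_0,\xi_0\rangle\geqslant|\eta|^2/\Lambda\geqslant\tau^{3/2}/C,
\qquad
\min F\geqslant\tfrac32\log\tau+\frac{AD}{\tau}-C\geqslant-C .
\]

At an arbitrary point $(t,x,e)$ it follows that $\log\langle\sigma e,e\rangle\geqslant-C-3AD/(T-t)$, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:pot}
For each $f\in\K$ there is exactly one potential $\varphi^f$ with $\varphi^f_T=f$. It is smooth up to time $T$ if $f\in\K^\circ$. All potentials satisfy $m_t\leqslant\Lambda(t)$, the bounds \eqref{eq:bounds}, and the derivative bounds of Theorem \ref{thm:reg}. If $f_n\to f$ in $\K$, then $\varphi^{f_n}\to\varphi^f$ uniformly on $[0,T]\times N$ and in $C^\infty_{\textnormal{loc}}([0,T)\times N)$.
\end{proposition}

\begin{proof}
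Uniqueness follows from Lemma \ref{lem:comp}. Let $f\in\K^\circ$. By \ref{A} there is a smooth solution near time $T$. Suppose that it has been continued to $(t_\ast,T]$ with $t_\ast\geqslant0$. By Lemmas \ref{lem:upper} and \ref{lem:lower} and by \ref{A}, the tensors $\sigma,\sigma^{-1}$ and all derivatives of $\varphi$ stay bounded as $t\downarrow t_\ast$. So the solution extends smoothly to $t_\ast$, with $\varphi_{t_\ast}\in\K^\circ$, and then beyond. It therefore exists on $[0,T]$, and satisfies all the stated bounds with constants independent of $f$.

For $f\in\K$, take $f_n\in\K^\circ$ with $f_n\to f$. The potentials $\varphi^{f_n}$ converge uniformly by Lemma \ref{lem:comp}, and in $C^\infty_{\textnormal{loc}}$ by the derivative bounds. The limit is a potential with the same bounds. Every potential arises in this way, as its terminal value lies in $\K$. The same argument proves the last assertion.
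\end{proof}

\section{Existence and optimality of Bass martingales}\label{sec:exist}

\noindent We fix $\mu,\nu\in\PP(N)$ and prove Theorem \ref{thm:main} in three steps. No compactness of the set of competing martingales will be needed.

\begin{lemma}\label{lem:diff}
For every $f\in\K$ there is a Bass martingale $X^f$ with potential $\varphi^f$ and initial law $\mu$. It is unique in law, and
\begin{equation}\label{eq:m}
\E\big[m_t(X^f_t)\big]=\int m_0\,d\mu\leqslant\Lambda(0),\qquad0\leqslant t<T.
\end{equation}
The map $f\mapsto\nu^f\coloneqq\Law(X^f_T)$ is weakly continuous on $\K$.
\end{lemma}

\begin{proof}
By \ref{Bf}, the diffusion $X=X^f$ exists and is unique in law on $[0,T)$. The identity $Lm=0$ gives \eqref{eq:m}. As $|\sigma_t|^2\leqslant\Lambda(t)m_t$, we deduce
\[
\E\int_t^T|\sigma_s(X_s)|^2\,ds\leqslant\Lambda(0)\int_t^T\Lambda(s)\,ds\leqslant C\sqrt{T-t}.
\]
Thus, for $h\in C^\infty(N)$, the martingale \eqref{eq:mart} is bounded in $L^2$ and its integral term has integrable variation. Taking for $h$ the coordinates of an embedding of $N$ into a Euclidean space, we see that $X_t$ converges almost surely as $t\uparrow T$. The extended process is a martingale on $[0,T]$, and
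\[
\big|\E[h(X^f_T)]-\E[h(X^f_t)]\big|\leqslant C\|\nabla^2h\|_\infty\sqrt{T-t}
\]
uniformly in $f$. For $t<T$, the map $f\mapsto\E[h(X^f_t)]$ is continuous by Proposition \ref{prop:pot} and \ref{Bf}. Hence so is $f\mapsto\int h\,d\nu^f$.
\end{proof}

\begin{lemma}\label{lem:VI}
There is $f\in\K$ such that
\begin{equation}\label{eq:VI}
\int(h-f)\,d(\nu^f-\nu)\leqslant0\qquad\text{for all }h\in\K .
\end{equation}
\end{lemma}

\begin{proof}
The functional $J(f)\coloneqq\D(\varphi^f;\mu,\nu)$ is continuous on $\K$ and invariant under adding constants. By Lemma \ref{lem:K} it has a maximizer $f$. Let $k\in\K$. Applying Lemma \ref{lem:ver} to $X^k$, once with $\varphi^f$ and once with $\varphi^k$, gives $\D(\varphi^f;\mu,\nu^k)\leqslant\D(\varphi^k;\mu,\nu^k)$. Hence
\[
0\leqslant J(f)-J(k)\leqslant2\int(f-k)\,d(\nu^k-\nu).
\]
We conclude by Minty's device: take $k=f+\varepsilon(h-f)$, divide by $\varepsilon$, and let $\varepsilon\downarrow0$ using Lemma \ref{lem:diff}.
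\end{proof}

The function $f$ may saturate the constraint defining $\K$, so we cannot perturb it in an arbitrary direction. We perturb the potential at time $T-\tau$ instead. This gives room of order $\sqrt\tau$, at a cost of order $\tau$ in \eqref{eq:VI}.

\begin{lemma}\label{lem:hit}
If $f\in\K$ satisfies \eqref{eq:VI}, then $\nu^f=\nu$.
\end{lemma}

\begin{proof}
Write $\varphi=\varphi^f$ and $X=X^f$. Fix $t<T$ and put $\tau\coloneqq T-t$. Since $\partial_s\varphi\geqslant-d/2$,
\begin{equation}\label{eq:hit1}
\int(\varphi_t-f)\,d\nu\leqslant\tfrac d2\tau .
\end{equation}
Consider $(s,x)\mapsto\varphi_s(x)-\varphi_t(x)$ for $t\leqslant s<T$, with $t$ frozen. By \eqref{eq:L} and $\nabla^2\varphi_t\geqslant-I$, its image under $L$ is at most
\[
-\tfrac12|\sigma_s-I|^2+\tfrac12|\sigma_s|^2=m_s-\tfrac d2 .
\]
It\^o's formula and \eqref{eq:m} yield
\begin{equation}\label{eq:hit2}
\int(f-\varphi_t)\,d\nu^f=\E\big[\varphi_T(X_T)-\varphi_t(X_T)\big]\leqslant\big(\Lambda(0)-\tfrac d2\big)\tau .
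\end{equation}
Let $k\in\K^\circ$. As $I+\nabla^2\varphi_t\geqslant I/\Lambda(t)$, the function $h\coloneqq\varphi_t+k/\Lambda(t)$ belongs to $\K^\circ$. Inserting it in \eqref{eq:VI} and using \eqref{eq:hit1} and \eqref{eq:hit2}, we obtain
\[
\int k\,d(\nu^f-\nu)\leqslant\Lambda(0)\Lambda(t)\,\tau .
\]
The right-hand side tends to zero as $t\uparrow T$. For every smooth $k$ and small $\varepsilon>0$, both $\varepsilon k$ and $-\varepsilon k$ lie in $\K^\circ$. Therefore $\nu^f=\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemmas \ref{lem:diff}--\ref{lem:hit} provide a Bass martingale $\hat X$ from $\mu$ to $\nu$, with potential $\hat\varphi$ and volatility field $\hat\sigma$. By Lemma \ref{lem:ver}, its cost is $\D(\hat\varphi;\mu,\nu)$, and every competitor has cost at least $\D(\varphi;\mu,\nu)$ for every potential $\varphi$. This proves that $\hat X$ is optimal, as well as the equality in \eqref{eq:duality}. The bound by $D^2$ follows from Lemmas \ref{lem:K} and \ref{lem:comp}.

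If $X$ is any optimizer, Lemma \ref{lem:ver} gives $\theta_t=\hat\sigma_t(X_t)$ almost everywhere. By Lemma \ref{lem:diff}, $X$ has the law of $\hat X$.

If $\varphi$ is any maximizer, Lemma \ref{lem:ver} gives $\sigma_t(\hat X_t)=\hat\sigma_t(\hat X_t)$ almost everywhere. As $\hat X_t$ has a positive density for $0<t<T$, we get $\nabla^2(\varphi_t-\hat\varphi_t)=0$ for these $t$. So $\varphi_t-\hat\varphi_t$ is constant on $N$, and by \eqref{eq:HJB} the constant does not depend on $t$. Finally, the potential of any Bass martingale from $\mu$ to $\nu$ is a maximizer, by the first paragraph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
The bounds on $\sigma$ are contained in Proposition \ref{prop:pot}. By Lemma \ref{lem:K}, every potential satisfies $|\D(\varphi;\mu,\nu)-\D(\varphi;\mu',\nu')|\leqslant2D\delta$. Together with \eqref{eq:duality} this gives \eqref{eq:stab1}. Let $\varphi'$ be the potential of $(\mu',\nu')$. By Lemma \ref{lem:ver} and $\sigma'_t\leqslant\Lambda(t)I$,
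\[
\E\int_0^T\frac{|\sigma_t-\sigma_t'|^2(\hat X_t)}{\Lambda(t)}\,dt\leqslant MT_T(\mu,\nu)-\D(\varphi';\mu,\nu)\leqslant4D\delta .
\]
Since $\int_0^T\Lambda(t)\,dt=dT+4D\sqrt{dT}$, the Cauchy--Schwarz inequality gives \eqref{eq:stab2}.
\end{proof}

To see that \eqref{eq:bounds} is of sharp order, take $d=1$ and $v'(z)=\lfloor z+\frac12\rfloor$ in \eqref{eq:flat}. Then $v(z)-z^2/2$ is periodic, so \eqref{eq:flat} defines a potential on $\R/\mathbb Z$. With $\tau=T-t$, the volatility $\sigma_t$ has the same range as
\[
v_t''(z)=(2\pi\tau)^{-1/2}\sum_{k\in\mathbb Z}e^{-(z-k-1/2)^2/(2\tau)} .
\]
We have $v_t''(\frac12)\geqslant(2\pi\tau)^{-1/2}$, whereas $v_t''(0)=e^{-(1+o(1))/(8\tau)}$ as $\tau\downarrow0$.

\section{The Bass functional and sectional curvature}\label{sec:curv}

\noindent For tangent vectors $u,u'$ at a point, let $K(u,u')$ be the sectional curvature of their span multiplied by $|u\wedge u'|^2$, and zero if they are linearly dependent. Put $c\coloneqq\dist^2/2$ and
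\[
Qf(y)\coloneqq\min_{x\in N}\big(f(x)+c(x,y)\big),\qquad f\in C(N).
\]
Kantorovich duality \cite[Theorem 5.10]{Vi09} states that, for $\beta,\beta'\in\PP(N)$,
\begin{equation}\label{eq:Kant}
\tfrac12\W_2^2(\beta,\beta')=\max_{f\in C(N)}\Big(\int Qf\,d\beta-\int f\,d\beta'\Big),
\end{equation}
and that some maximizer satisfies $f=\sup_y\big(Qf(y)-c(\cdot,y)\big)$.

For $f\in\K^\circ$ we write $G_f(x)\coloneqq\exp_x\nabla f(x)$ and $\sigma\coloneqq(I+\nabla^2f)^{-1}$. Given $x$, let $(e_i)$ be an orthonormal eigenbasis of $\sigma(x)$ with eigenvalues $\lambda_i$, and let $e_i(s)$ be its parallel transport along $\omega(s)\coloneqq\exp_x(s\nabla f(x))$. We set
\[
\mathcal R_f(x)\coloneqq\sum_i\int_0^1\big((1-s)\lambda_i+s\big)^2K\big(e_i(s),\dot\omega(s)\big)\,ds .
\]

\begin{lemma}\label{lem:second}
Let $f\in\K^\circ$ and let $x$ attain the minimum in $Qf(y)$. Then $y=G_f(x)$. If $k$ is smooth and $Qf-k$ has a minimum at $y$, then
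\[
\Delta k(y)\leqslant d-\tr\sigma(x)-\mathcal R_f(x).
\]
\end{lemma}

\begin{proof}
Let $\omega\colon[0,1]\to N$ be a minimizing geodesic from $x$ to $y$. It minimizes $f(\omega(0))+\frac12\int_0^1|\dot\omega|^2$ among curves ending at $y$. The first variation formula gives $\dot\omega(0)=\nabla f(x)$, so $y=G_f(x)$.

Under the assumption on $k$, the curve $\omega$ minimizes $f(\omega(0))+\frac12\int_0^1|\dot\omega|^2-k(\omega(1))$ among all curves. The second derivative at $r=0$ along $\omega_r(s)\coloneqq\exp_{\omega(s)}\big(r((1-s)\lambda_i+s)e_i(s)\big)$ is therefore nonnegative, that is,
\[
\nabla^2k\big(e_i(1),e_i(1)\big)\leqslant\lambda_i^2(\lambda_i^{-1}-1)+(1-\lambda_i)^2-\int_0^1\big((1-s)\lambda_i+s\big)^2K(e_i,\dot\omega)\,ds .
\]
The first two terms on the right add up to $1-\lambda_i$. Now sum over $i$.
\end{proof}

\begin{proposition}\label{prop:pos}
Assertion (1) of Theorem \ref{thm:curv} holds. Moreover, if $K\geqslant0$ and $\B_T(\alpha)=MT_T(\mu,\nu)$, then $\alpha=\hat\alpha$.
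\end{proposition}

\begin{proof}
Suppose that $K\geqslant0$ and fix $\alpha$. Let $f=\sup_y(Qf(y)-c(\cdot,y))$ be a maximizer in \eqref{eq:Kant} for the pair $(\alpha P_T,\nu)$. By Toponogov's theorem, $s\mapsto s^2/2-c(\omega(s),y)$ is convex along every unit speed geodesic. Hence $f\in\K$ by \ref{Cf}. Put $\varphi\coloneqq\varphi^f$, $w_t\coloneqq Q\varphi_t$ and $k_t\coloneqq P_{T-t}Qf$.

We claim that $k\leqslant w$. Otherwise, for small $\varepsilon>0$, the continuous function $w-k+\varepsilon(T-t)$ has a negative minimum at a point $(t,y)$, and necessarily $t<T$. Let $x$ attain the minimum in $Q\varphi_t(y)$. Then $s\mapsto\varphi_s(x)-k_s(y)+\varepsilon(T-s)$ is minimal at $s=t$, so that
\[
\tfrac12\big(\tr\sigma_t(x)-d\big)+\tfrac12\Delta k_t(y)\geqslant\varepsilon .
\]
This contradicts Lemma \ref{lem:second} and proves the claim. Using the claim, then \eqref{eq:Kant}, and then \eqref{eq:duality}, we find
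\begin{align*}
\tfrac12\W_2^2(\alpha P_T,\nu)&=\int k_0\,d\alpha-\int f\,d\nu\leqslant\int Q\varphi_0\,d\alpha-\int f\,d\nu\\
&\leqslant\tfrac12\W_2^2(\alpha,\mu)+\tfrac12\D(\varphi;\mu,\nu)\leqslant\tfrac12\W_2^2(\alpha,\mu)+\tfrac12MT_T(\mu,\nu).
\end{align*}
Thus $\B_T(\alpha)\leqslant MT_T(\mu,\nu)$.

If equality holds, the last step shows that $\varphi$ is a maximizer in \eqref{eq:duality}, so $\varphi-\hat\varphi$ is constant. The preceding step shows that an optimal coupling of $\mu$ and $\alpha$ is concentrated on pairs $(x,y)$ such that $x$ attains the minimum in $Q\varphi_0(y)$. For such pairs $y=G_{\varphi_0}(x)$ by Lemma \ref{lem:second}. Hence $\alpha=\hat\alpha$.

\smallskip

Conversely, suppose that the inequality in (1) always holds. Let $e,u\in T_xN$ be orthonormal, put $y\coloneqq\exp_x(\varepsilon u)$ with $\varepsilon>0$ small, and take
\[
\alpha=\delta_y,\qquad\mu=\delta_x,\qquad\nu=\tfrac12\big(\delta_{\exp_x(re)}+\delta_{\exp_x(-re)}\big).
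\]
Every potential satisfies $\varphi_0\leqslant\varphi_T+dT/2$ and $\varphi_T(x)-\int\varphi_T\,d\nu\leqslant r^2/2$. By \eqref{eq:duality}, $MT_T(\mu,\nu)\leqslant r^2+dT$. Letting $T\downarrow0$ we obtain $\int c(\cdot,y)\,d\nu-c(x,y)\leqslant r^2/2$. Letting $r\downarrow0$ gives $\nabla_x^2c(x,y)(e,e)\leqslant1$. The standard expansion
\[
\nabla^2_xc(x,y)(e,e)=1-\tfrac{\varepsilon^2}{3}K(e,u)+O(\varepsilon^3)
\]
shows that $K(e,u)\geqslant0$.
\end{proof}

\begin{proposition}\label{prop:neg}
Assertion (2) of Theorem \ref{thm:curv} holds.
\end{proposition}

\begin{proof}
Let $\varphi$ be the potential of $(\mu,\nu)$ and put $w_t\coloneqq Q\varphi_t$. Both implications use the following observation. Suppose that
\begin{equation}\label{eq:min}
\text{every }x\in N\text{ attains the minimum in }Q\varphi_0\big(G_{\varphi_0}(x)\big).
\end{equation}
Then the coupling induced by $G_{\varphi_0}$ and \eqref{eq:Kant} give $\frac12\W_2^2(\hat\alpha,\mu)=\int w_0\,d\hat\alpha-\int\varphi_0\,d\mu$. By \eqref{eq:duality} it follows that
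\begin{equation}\label{eq:gap}
\tfrac12\big(\B_T(\hat\alpha)-MT_T(\mu,\nu)\big)=\int(P_Tw_T-w_0)\,d\hat\alpha+\Gamma,
\end{equation}
where, again by \eqref{eq:Kant},
\[
\Gamma\coloneqq\tfrac12\W_2^2(\hat\alpha P_T,\nu)-\int w_T\,d(\hat\alpha P_T)+\int\varphi_T\,d\nu\geqslant0 .
\]

\smallskip
\noindent\emph{Step 1: the inequality for $K\leqslant0$.} We lift $\varphi$ and $w$ to the universal cover, and write $\tilde c$ for half its squared distance. Then $w_t(y)=\min_x(\varphi_t(x)+\tilde c(x,y))$. By the Cartan--Hadamard theorem $\tilde c$ is smooth, and the second variation formula gives
\[
\nabla^2\tilde c\big((u,e),(u,e)\big)\geqslant|u-e|^2,
\]
where the tangent spaces at $x$ and $y$ are identified by parallel transport. For $t<T$, the Hessian of $\varphi_t+\tilde c(\cdot,y)$ is thus at least $\sigma_t^{-1}>0$. So this function has exactly one critical point, which is its minimizer and depends smoothly on $(t,y)$. For $y=G_{\varphi_t}(x)$ the critical point is $x$. Since the covering map does not increase distances, \eqref{eq:min} follows. Moreover $w$ is smooth for $t<T$, with $\partial_tw_t(y)=\partial_t\varphi_t(x)$ and
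\begin{align*}
\nabla^2w_t(y)(e,e)&=\min_u\Big(\nabla^2\varphi_t(x)(u,u)+\nabla^2\tilde c\big((u,e),(u,e)\big)\Big)\\
&\geqslant\min_u\big(\langle\sigma_t^{-1}u,u\rangle-2\langle u,e\rangle+|e|^2\big)=|e|^2-\langle\sigma_te,e\rangle .
\end{align*}
Taking the trace and using \eqref{eq:HJB}, we get $(\partial_t+\frac12\Delta)w\geqslant0$. Hence $P_Tw_T\geqslant w_0$, and the right-hand side of \eqref{eq:gap} is nonnegative.

\smallskip
\noindent\emph{Step 2: a test function.} For the converse, suppose that $K(e_1,u)>0$ for some orthonormal $e_1,u\in T_{x_0}N$. Complete $e_1$ to an orthonormal basis and choose $a\in(0,1)$ so small that
\[
\kappa\coloneqq\tfrac13(a^{-2}+a^{-1}+1)K(e_1,u)+\sum_{i\geqslant2}K(e_i,u)>0 .
\]
Choose $r_0>0$ below the convexity radius of $N$ such that $\nabla_x^2c(x,y)\geqslant(1-\frac a2)I$ whenever $\dist(x,y)\leqslant r_0$. Let $\mathcal O$ be the set of smooth $f$ with $|\nabla f|<r_0$ and $I+\nabla^2f>\frac a2I$.

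Let $f\in\mathcal O$ and $y\in N$. Any solution of $G_f(x)=y$ is a critical point of $f+c(\cdot,y)$ in the convex ball of radius $r_0$ about $y$, and this function has a positive definite Hessian on that ball. So there is at most one solution. By Lemma \ref{lem:second}, a minimizer in $Qf(y)$ is a solution. By the implicit function theorem, $G_f$ is a diffeomorphism and $Qf$ is smooth, and both depend smoothly on parameters in $f$. In particular \eqref{eq:min} holds whenever $\varphi_0\in\mathcal O$.

Take a smooth $b$ with $|\nabla b|\leqslant1$, $b(x_0)=0$ and $\nabla b(x_0)=e_1$. A suitable function of the distance from $\exp_{x_0}(-r_0e_1/2)$ will do. Take a smooth $h$ with $\nabla h(x_0)=u$ and $\nabla^2h(x_0)=0$. Put
\[
f\coloneqq(1-a)\,\varepsilon^2\cos(b/\varepsilon)+\varepsilon h .
\]
Then $\nabla f=O(\varepsilon)$ and $\nabla^2f=-(1-a)\cos(b/\varepsilon)\,\nabla b\otimes\nabla b+O(\varepsilon)$. At $x_0$ we have $\nabla f=\varepsilon u$ and $\sigma=\operatorname{diag}(a^{-1},1,\dots,1)$, so that $\mathcal R_f(x_0)=\varepsilon^2\kappa+O(\varepsilon^3)$. We fix $\varepsilon>0$ so small that $f\in\mathcal O$ and $\mathcal R_f(x_0)>0$. By Lemma \ref{lem:second} with $k=Qf$, the smooth function
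\[
H\coloneqq\tfrac12\big(\tr\sigma-d+(\Delta Qf)\circ G_f\big)
\]
is negative at $x_0$. We fix $\mu$ with a smooth positive density such that $\int H\,d\mu<0$.

\smallskip
\noindent\emph{Step 3: short horizons.} In this step constants may depend on $f$ and $\mu$, but not on $T$. Let $\psi$ be the potential with horizon $1$ and terminal value $f$, which is smooth on $[0,1]\times N$. For $T\leqslant1$ put $\varphi_t\coloneqq\psi_{1-T+t}$, and let $\nu$ be the terminal law of the corresponding Bass martingale started from $\mu$. Then $\varphi$ is the potential of $(\mu,\nu)$ with horizon $T$.

For small $T$ all $\varphi_t$ lie in $\mathcal O$. So \eqref{eq:gap} applies, and $w$ is smooth with bounds independent of $T$. At time $T$ we have $(\partial_t+\frac12\Delta)w=H\circ G_f^{-1}$. Therefore
\begin{equation}\label{eq:first}
\int(P_Tw_T-w_0)\,d\hat\alpha=\int_0^T\!\!\int P_t\big(\partial_t+\tfrac12\Delta\big)w_t\,d\hat\alpha\,dt=T\int H\,d\mu+o(T).
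\end{equation}

It remains to estimate $\Gamma$. The function $c(x,y)+f(x)-Qf(y)$ is bounded and nonnegative. It vanishes on the graph of $G_f$ and is smooth near this graph. So it is at most $C\,\dist^2(G_f(x),y)$, and consequently
\[
\Gamma\leqslant C\,\W_2^2\big(\hat\alpha P_T,G_f(\nu)\big).
\]
We have $G_{\varphi_0}=G_f+O(T)$ in every $C^k$. The Fokker--Planck equation leading from $\mu$ to $\nu$ has coefficients which are smooth and elliptic uniformly in $T$. Hence the densities of $\hat\alpha P_T$ and of $G_f(\nu)$ are both uniformly within $O(T)$ of the positive density of $G_f(\mu)$. Join these two densities linearly. The flux can be taken to be $\nabla\chi$, where $\Delta\chi$ is their difference, and $\|\nabla\chi\|_{L^2}=O(T)$ by the Poincar\'e inequality. The Benamou--Brenier formula gives $\Gamma=O(T^2)$.

Together with \eqref{eq:gap} and \eqref{eq:first}, this shows that $\B_T(\hat\alpha)<MT_T(\mu,\nu)$ for small $T$.
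\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curv}]
By Propositions \ref{prop:pos} and \ref{prop:neg}, only (3) remains. If $N$ is flat, then (1) and (2) give $\sup\B_T=MT_T(\mu,\nu)$. Conversely, suppose that this equality always holds. Then $K\geqslant0$ by (1). The functional $\B_T$ is continuous on the compact set $\PP(N)$ and so has a maximizer, which is $\hat\alpha$ by Proposition \ref{prop:pos}. Thus $\B_T(\hat\alpha)=MT_T(\mu,\nu)$ for all $\mu,\nu,T$, and (2) gives $K\leqslant0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An07} B.~Andrews. Pinching estimates and motion of hypersurfaces by curvature functions. \emph{J. Reine Angew. Math.}, 608:17--33, 2007.

\bibitem{BBHK20} J.~Backhoff-Veraguas, M.~Beiglb\"ock, M.~Huesmann, and S.~K\"allblad. Martingale Benamou--Brenier: a probabilistic perspective. \emph{Ann. Probab.}, 48(5):2258--2289, 2020.

\bibitem{BBST23} J.~Backhoff-Veraguas, M.~Beiglb\"ock, W.~Schachermayer, and B.~Tschiderer. Existence of Bass martingales and the martingale Benamou--Brenier problem in $\R^d$. arXiv:2306.11019, 2023.

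\bibitem{BPS24} J.~Backhoff-Veraguas, G.~Pammer, and W.~Schachermayer. The gradient flow of the Bass functional in martingale optimal transport. arXiv:2407.18781, 2024.

\bibitem{BST23} J.~Backhoff-Veraguas, W.~Schachermayer, and B.~Tschiderer. The Bass functional of martingale transport. arXiv:2309.11181, 2023.

\bibitem{BBV26} A.~Baradat, J.-D.~Benamou, and F.-X.~Vialard. Martingale and signed diffusive optimal transport: geodesics and gradient flows. arXiv:2611.19210, 2026.

\bibitem{Ba83} R.~Bass. Skorokhod imbedding via stochastic integrals. In \emph{S\'eminaire de Probabilit\'es XVII}, Lecture Notes in Math. 986, pages 221--224. Springer, 1983.

\bibitem{BHP26} M.~Beiglb\"ock, M.~Hasenbichler, and G.~Pammer. Bass martingales need not stretch. arXiv:2611.06758, 2026.

\bibitem{Br91} Y.~Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.}, 44(4):375--417, 1991.

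\bibitem{BJ22} M.~Br\"uckerhoff and N.~Juillet. Instability of martingale optimal transport in dimension $d\geq2$. \emph{Electron. Commun. Probab.}, 27, 2022.

\bibitem{Do99} S.~K. Donaldson. Moment maps and diffeomorphisms. \emph{Asian J. Math.}, 3(1):1--15, 1999.

\bibitem{Em89} M.~\'Emery. \emph{Stochastic Calculus in Manifolds}. Springer, 1989.

\bibitem{EM91} M.~\'Emery and G.~Mokobodzki. Sur le barycentre d'une probabilit\'e dans une vari\'et\'e. In \emph{S\'eminaire de Probabilit\'es XXV}, Lecture Notes in Math. 1485, pages 220--233. Springer, 1991.

\bibitem{GMO26} N.~Gozlan, H.~Malamut, and S.-I.~Ohta. A Brenier--Strassen theorem on $\mathrm{CAT}(\kappa)$ spaces. arXiv:2607.26671, 2026.

\bibitem{GW79} R.~E. Greene and H.~Wu. $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 12(1):47--84, 1979.

\bibitem{Ha82} R.~S. Hamilton. Three-manifolds with positive Ricci curvature. \emph{J. Differential Geom.}, 17(2):255--306, 1982.

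\bibitem{HT19} M.~Huesmann and D.~Trevisan. A Benamou--Brenier formulation of martingale optimal transport. \emph{Bernoulli}, 25(4A):2729--2757, 2019.

\bibitem{Ke90} W.~S. Kendall. Probability, convexity, and harmonic maps with small image I: uniqueness and fine existence. \emph{Proc. London Math. Soc. (3)}, 61(2):371--406, 1990.

\bibitem{KM18} C.~Ketterer and A.~Mondino. Sectional and intermediate Ricci curvature lower bounds via optimal transport. \emph{Adv. Math.}, 329:781--818, 2018.

\bibitem{Kr87} N.~V. Krylov. \emph{Nonlinear Elliptic and Parabolic Equations of the Second Order}. Reidel, 1987.

\bibitem{Li96} G.~M. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{Lo09} G.~Loeper. On the regularity of solutions of optimal transportation problems. \emph{Acta Math.}, 202(2):241--283, 2009.

\bibitem{Lo18} G.~Loeper. Option pricing with linear market impact and nonlinear Black--Scholes equations. \emph{Ann. Appl. Probab.}, 28(5):2664--2726, 2018.

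\bibitem{Lu24} S.~Lu. Interior $C^2$ estimate for Hessian quotient equation in general dimension. arXiv:2401.12229, 2024.

\bibitem{MTW05} X.-N.~Ma, N.~S. Trudinger, and X.-J.~Wang. Regularity of potential functions of the optimal transportation problem. \emph{Arch. Ration. Mech. Anal.}, 177(2):151--183, 2005.

\bibitem{Mc01} R.~J. McCann. Polar factorization of maps on Riemannian manifolds. \emph{Geom. Funct. Anal.}, 11(3):589--608, 2001.

\bibitem{vRS05} M.-K.~von Renesse and K.-T.~Sturm. Transport inequalities, gradient estimates, entropy, and Ricci curvature. \emph{Comm. Pure Appl. Math.}, 58(7):923--940, 2005.

\bibitem{ST24} W.~Schachermayer and B.~Tschiderer. The decomposition of stretched Brownian motion into Bass martingales. arXiv:2406.10656, 2024.

\bibitem{Sr25} M.~Sroka. Remarks on Hessian quotient equations on Riemannian manifolds. arXiv:2501.03386, 2025.

\bibitem{SV79} D.~W. Stroock and S.~R.~S. Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.

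\bibitem{TT13} X.~Tan and N.~Touzi. Optimal transportation under controlled stochastic dynamics. \emph{Ann. Probab.}, 41(5):3201--3240, 2013.

\bibitem{Vi09} C.~Villani. \emph{Optimal Transport. Old and New}. Springer, 2009.

\end{thebibliography}
\end{document}
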